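\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\algorithmicrequire}{\textbf{Input:}}
\renewcommand{\algorithmicensure}{\textbf{Output:}}

\begin{document}

\title{A Subcubic Strongly Polynomial Algorithm\\ for Weighted Matching in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized strongly polynomial algorithm that finds a minimum-cost perfect matching in a general graph with arbitrary real costs in expected time $n^{5/2+o(1)}$. On dense graphs this improves the $O(n^3)$ bound of Gabow and Lawler from the 1970s. Up to the $n^{o(1)}$ factor, it matches the time that scaling algorithms need on such graphs for polynomially bounded integer costs.

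Firstly, we carry over to matchings the black-box passage from approximate to exact solutions that Dadush, V\'egh, and Zambelli developed for submodular function minimization. Blossoms take the place of their ring families.

Secondly, we normalize the costs with the help of edge weights that are rescaled as the algorithm runs. We prove that a vertex is then badly normalized only polylogarithmically often. This allows most approximate solutions to be computed in sparse graphs.

The stated bound uses a recent almost-linear time algorithm for unweighted matching. With the Mucha--Sankowski algorithm in its place, the running time is $O(n^{2.69})$.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices and $m$ edges, and let $c:E\to\R$. The \emph{minimum-cost perfect matching} problem is
\begin{equation}\label{prob}
\min\{c(M)\,:\, M\subseteq E \text{ is a perfect matching of } G\}.\tag{MCPM}
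\end{equation}
It is equivalent to maximum-weight matching, and it contains the shortest path problem in undirected graphs with negative edges (see \cite{Schrijver}).

We work in the arithmetic model. Costs may be added, subtracted, compared, and multiplied or divided by polynomially bounded integers in unit time. For rational input, a strongly polynomial algorithm must also keep all numbers of polynomial encoding length.

Edmonds \cite{Edmonds} solved \eqref{prob} in strongly polynomial time in 1965. Gabow \cite{Gabow73} and Lawler \cite{Lawler} implemented his algorithm in time $O(n^3)$. Better data structures led to $O(mn\log n)$ \cite{GMG} and finally to Gabow's bound $O(mn+n^2\log n)$ \cite{Gabow18}. To our knowledge this is the best strongly polynomial bound in the literature, and it is still cubic on dense graphs.

The problem can be solved faster when the costs are integers of absolute value at most $W$. The scaling algorithms of Gabow and Tarjan \cite{GT} and of Duan, Pettie, and Su \cite{DPS} take time $\Ot(m\sqrt n\log(nW))$, where $\Ot$ hides powers of $\log n$. The algebraic algorithm of Cygan, Gabow, and Sankowski \cite{CGS} takes time $\Ot(Wn^\omega)$, where $\omega<2.38$ is the exponent of matrix multiplication. These results leave open whether time $O(n^{3-\eps})$ can be achieved with no restriction on the costs.

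\paragraph{Our contributions} We answer this question in the affirmative. Let $\MM(n)$ bound the time needed to find a maximum \emph{cardinality} matching in an $n$-vertex graph with probability at least $2/3$. We assume that $n^2\le \MM(n)=O(n^{5/2})$ and that $\MM(n)/n$ is nondecreasing.

\begin{theorem}\label{thm:main}
There is a randomized strongly polynomial algorithm for \eqref{prob} whose output is always correct and whose expected running time is $\Ot\big(n^{3/2}\sqrt{\MM(n)}\big)$.
\end{theorem}

The algorithm of Micali and Vazirani \cite{MV} gives the bound $\Ot(n^{11/4})$, and that of Mucha and Sankowski \cite{MS} gives $\Ot(n^{(3+\omega)/2})=O(n^{2.69})$. The recent preprint \cite{OpenAI} finds a maximum cardinality matching with probability at least $2/3$ in time $(n+m)^{1+o(1)}$, which gives $n^{5/2+o(1)}$. The proof combines three techniques.

\medskip\noindent
\emph{From approximate to exact solutions.} Dadush, V\'egh, and Zambelli \cite{DVZ} convert any approximate oracle for submodular function minimization into a strongly polynomial algorithm. An approximate solution reveals constraints satisfied by every optimum, and these are used to contract the instance and shrink its numbers. This principle goes back to Tardos \cite{Tardos}. Following Lee, Sidford, and Wong \cite{LSW}, they call the oracle on a small part of the instance, and charge each call to the progress it produces. Approximate solvers are used in a similar spirit for maximum flow in \cite{DOSV}.

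We follow this plan, with the Gabow--Tarjan algorithm as the oracle. The quantities we approximate are the optimal costs of perfect matchings in all the graphs $G-r$. Their exact values determine a canonical dual solution \cite{Gabow85,CGS}. Their approximate values already identify edges to delete and blossoms to contract. This alone gives no speedup, since the costs may have $\Theta(m)$ different orders of magnitude.

\medskip\noindent
\emph{Rescaling the edges.} Before each oracle call we subtract a vertex potential from the costs, with the aim of making most of them negligible. The potential is read off a random spanning forest of low congestion \cite{Racke} with respect to auxiliary edge weights. An edge whose cost is still significant has its weight scaled up, so that later forests treat it better. As in the geometric rescaling of \cite{DVZ}, each failure changes the norm, and a potential function bounds the number of failures. Our update is diagonal, and in form it is the reweighting of Welzl \cite{Welzl} and Clarkson \cite{Clarkson}; see also the congestion balancing of \cite{BPS}.

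Reweighting shows that every \emph{edge} is badly normalized only polylogarithmically often. We deduce that the badly normalized edges have vertex covers in which every \emph{vertex} occurs only polylogarithmically often (Lemma~\ref{lem:cover}).

\medskip\noindent
\emph{Sparse relaxations.} Suppose that such a cover has at most $d$ vertices. The algorithm does not know the cover, but a sample of vertices taken at rate about $1/d$ is likely to miss it. From the sample we cover all but $O(nd)$ of the negligible edges by complete bipartite graphs. These may contain pairs that are not edges of $G$. We prove that adding such pairs hardly changes the optimum, and we replace each complete bipartite graph by a sparse gadget. Feder and Motwani \cite{FM} earlier compressed complete bipartite subgraphs of the input. Our sampling argument is modelled on those of \cite{KKT} and \cite{DK}.

\medskip
Section~\ref{sec:prelim} recalls matching duality and the subroutines we use. Section~\ref{sec:reduce} shows how to certify approximate values and use them for contraction. Section~\ref{sec:relax} develops the normalization and the sparse relaxation. Section~\ref{sec:alg} gives the algorithm and its analysis, and Section~\ref{sec:remarks} discusses consequences and limitations.

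\section{Preliminaries}\label{sec:prelim}

Background on matchings can be found in \cite[Chapters 24--26]{Schrijver}. All graphs are simple. An event holds \emph{with high probability} if it fails with probability at most $n^{-C}$, for a constant $C$ of our choice.

An \emph{$r$-matching} is a perfect matching of $G-r$. The \emph{value} $a(r)$ is the minimum cost of an $r$-matching, and $G$ is \emph{factor-critical} if all values are finite. We will compute all values of a factor-critical graph, and an optimal $r$-matching for a given $r$. This solves \eqref{prob}: add a new vertex $r$, and add every missing edge with cost $1+2n\max_e|c(e)|$.

\paragraph{Dual solutions} A \emph{dual} consists of a vector $\pi\in\R^V$ and numbers $z_S\ge0$ supported on a laminar family of sets $S\subseteq V$ with $|S|\ge2$. For every pair of distinct vertices, adjacent or not, we put
\[
\varphi(uv):=\pi_u+\pi_v-\sum_{S\ni u,v}z_S .
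\]
We require the \emph{slack} $s(e):=c(e)-\varphi(e)$ to be nonnegative on every edge. Edges with zero slack are \emph{tight}. For a set $M$ of disjoint pairs, the \emph{deficiency} $\df_S(M)\ge0$ is $\lfloor|S|/2\rfloor$ minus the number of pairs of $M$ inside $S$. If $M$ partitions $V-r$, then
\begin{equation}\label{eq:weak}
\varphi(M)=\ell(r)+\sum_S z_S\,\df_S(M),\qquad\text{where}\quad \ell(r):=\pi(V-r)-\sum_S z_S\lfloor|S|/2\rfloor .
\end{equation}
In particular $\ell(r)\le a(r)$.

\paragraph{Blossoms} Given a laminar family, the \emph{children} of a set $S$ are its maximal proper subsets among the members of the family and the singletons. A dual is \emph{structured} if $z$ is supported on a laminar family of sets, called \emph{blossoms}, such that the children of each blossom are joined in an odd cycle by tight edges. Induction gives the following standard property.
\begin{itemize}
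\item[(P)] Every blossom $S$ is connected by tight edges. For each $v\in S$, there is a perfect matching of $S-v$ that consists of tight edges and has deficiency zero on all blossoms contained in $S$.
\end{itemize}
A \emph{structured pair} is a structured dual together with a matching of tight edges that has deficiency zero on all blossoms.

\subsection{Known algorithms used as subroutines}

The next three statements put known results in the form we need. Appendix~\ref{app} explains how they follow from the cited papers.

\begin{theorem}[Edmonds \cite{Edmonds}; Galil, Micali, and Gabow \cite{GMG}]\label{thm:edmonds}
Let $G$ have real costs and an $r$-matching for some $r$. Given a structured pair that exposes $k$ vertices, all values can be computed in time $\Ot(k(m+n))$. If $G$ is factor-critical and $n\ge3$, then it has a structured dual in which $V$ is a blossom.
\end{theorem}

\begin{theorem}[Gabow and Tarjan \cite{GT}]\label{thm:GT}
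Let the costs be integers of absolute value $n^{O(1)}$, and let a vertex of finite value be given. Then all values can be computed in time $\Ot(m\sqrt n)$.
\end{theorem}

\begin{theorem}[R\"acke \cite{Racke}; see also \cite{AF,BK,Madry}]\label{thm:forest}
There is $\alpha_0=\log^{O(1)}n$ with the following property. Given edge weights $w$ in $[1,n^{O(1)}]$, one can sample a spanning forest $T$ in time $\Ot(n^2)$ such that, for each fixed $B\subseteq E$, with probability at least $1/2$ the edges whose ends are joined in $T$ by a path meeting $B$ have total weight at most $\alpha_0w(B)$.
\end{theorem}

\section{From approximate values to contractions}\label{sec:reduce}

In this section and the next, $G$ is factor-critical and $3\le |V|\le n$. Take a structured dual $(\pi^*,z^*)$ in which $V$ is a blossom. Subtracting $z^*_V/2$ from every $\pi^*_v$, we may assume $z^*_V=0$. We call this the \emph{canonical dual}, and write $\varphi^*,s^*,\ell^*$ for the associated quantities. By (P) and \eqref{eq:weak} we have $a=\ell^*$, so $a+\pi^*$ is a constant vector.

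The \emph{width} of $G$ is the largest of the numbers $s^*(e)$ and $z^*_S$. If the width is zero, then every $r$-matching is optimal. The \emph{error} of an estimate $\hat a\in\R^V$ is
\[
\err(\hat a):=\min_{\kappa\in\R}\ \max_{v\in V}|\hat a(v)-a(v)-\kappa| .
\]

\paragraph{The dual of an estimate} The following construction is used for exact values in \cite{CGS}. For an edge $uv$ let $h(uv):=-\hat a(u)-\hat a(v)-c(uv)$, and let $G^t$ be the spanning subgraph of the edges with $h\ge t$. Let $t_0$ be the largest $t$ for which $G^t$ is connected. Put $\pi_v:=-\hat a(v)-t_0/2$. For $S\ne V$ with $|S|\ge2$, let $z_S$ be the length of the interval of those $t$ for which $S$ is a component of $G^t$.

If $\bar h(uv)$ is the largest $t$ for which $u$ and $v$ are connected in $G^t$, then $s(uv)=\bar h(uv)-h(uv)\ge0$. So $(\pi,z)$ is a dual. It can be computed from a maximum spanning tree in time $\Ot(n^2)$, and it does not change when a constant is added to $\hat a$.

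\begin{lemma}\label{lem:stable}
The dual of $a$ is $(\pi^*,z^*)$; in particular, the canonical dual is unique. If $\err(\hat a)\le\eps$, then the dual of $\hat a$ satisfies $|s(e)-s^*(e)|\le4\eps$ and $|z_S-z^*_S|\le4\eps$ for all $e$ and $S$.
\end{lemma}
\begin{proof}
For a blossom $S$ let $Z_S:=\sum_{S'\supseteq S}z^*_{S'}$. For the estimate $-\pi^*$ we have $h(uv)=Z_S-s^*(uv)$, where $S$ is the smallest blossom containing $u$ and $v$. By (P), the nontrivial components of $G^t$ are the maximal blossoms with $Z_S\ge t$. Hence $t_0=0$, and a blossom $S\ne V$ is a component exactly for $t\in(Z_S-z^*_S,Z_S]$. This proves the first claim.

For the second, shift $\hat a$ to lie within $\eps$ of $-\pi^*$. Passing from $-\pi^*$ to $\hat a$ changes $h$, and therefore $\bar h$, by at most $2\eps$. Moreover $z_S=\max\{0,t_1-t_2\}$, where $t_1$ is the largest $t$ for which $G^t[S]$ is connected and $t_2$ is the largest value of $h$ on an edge leaving $S$. Each of $t_1,t_2$ changes by at most $2\eps$.
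\end{proof}

\paragraph{Pieces} Let $\mathcal F$ be a laminar family of proper subsets of $V$, each of size at least two. For $S\in\mathcal F\cup\{V\}$, the \emph{piece} of $S$ is obtained from $G[S]$ by contracting the children of $S$. The numbers $n_i$ of vertices of the pieces satisfy
\begin{equation}\label{eq:sizes}
\sum_i(n_i-1)=|V|-1 .
\end{equation}
We write $S_v$ for the child of $S$ containing $v$, and $a_S$ for the values of $G[S]$. A singleton has value zero.

\begin{lemma}\label{lem:pieces}
Let $\mathcal F$ consist of canonical blossoms, and delete any set of edges with $s^*>0$. In the piece of $S$, give the edge $uv$ the cost $c(uv)+a_{S_u}(u)+a_{S_v}(v)$, and keep one cheapest edge from each parallel class.
\begin{enumerate}[(i)]
\item The piece is factor-critical. In its canonical dual each edge keeps its slack $s^*$, and the proper blossoms are the blossoms $S'\subsetneq S$ that meet several children, with weights $z^*_{S'}$.
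\item If $a'$ denotes the values of the piece, then $a_S(v)=a'(S_v)+a_{S_v}(v)$. An optimal $S_v$-matching of the piece, completed optimally inside each child, is an optimal $v$-matching of $G[S]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply (P) and \eqref{eq:weak} inside a blossom or singleton $C$. We get $a_C(v)=\beta_C-\pi^*_v$ for all $v\in C$ and some constant $\beta_C$. Only tight edges are needed for this, so the deletions do not matter.

Give each child $C$ of $S$ the potential $\beta_C-Z_S/2$, and keep $z^*$ on the blossoms listed in (i). Then every edge of the piece has slack $s^*$, and the odd cycles of tight edges survive. This is a structured dual in which the whole piece is a blossom, which proves (i).

Completing a matching of the piece shows that $a_S(v)\le a'(S_v)+a_{S_v}(v)$. Conversely, the optimal matching given by (P) leaves exactly one vertex of each child unmatched within that child. It therefore induces an $S_v$-matching of the piece of cost at most $a_S(v)-a_{S_v}(v)$.
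\end{proof}

Given $\hat a$ and $\eps\ge\err(\hat a)$, the operation \textsc{Reduce}$(\hat a,\eps)$ computes the dual of $\hat a$, deletes the edges with $s>4\eps$, and forms the pieces of $\mathcal F=\{S:z_S>4\eps\}$. By Lemma~\ref{lem:stable}, the deleted edges have $s^*>0$ and the sets of $\mathcal F$ have $z^*>0$. So Lemma~\ref{lem:pieces} applies. The width of each piece is at most $8\eps$, and at most the width of $G$. The next lemma supplies $\eps$.

\begin{lemma}\label{lem:certify}
There is a procedure \textsc{Certify}$(\hat a)$ with running time $\Ot(\MM(n))$ that always returns a number $\eps\ge\err(\hat a)$. With high probability, $\eps\le n^2\err(\hat a)$.
\end{lemma}
\begin{proof}
Compute the dual of $\hat a$. Say that $\tau\ge0$ \emph{passes} if, after deleting the edges with $s>\tau$, all pieces of $\{S:z_S>\tau\}$ are factor-critical. As just observed, every $\tau\ge4\err(\hat a)$ passes.

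Suppose that $\tau$ passes. Choosing matchings in the pieces from the top down, we obtain for each $r$ an $r$-matching with slacks at most $\tau$ and deficiency zero on all sets with $z_S>\tau$. The support of $z$ has at most $n-2$ sets, so \eqref{eq:weak} gives $0\le a(r)-\ell(r)\le n^2\tau/2$. Since $\ell-\hat a$ is constant, $\err(\hat a)\le n^2\tau/4$.

A piece is tested by one maximum cardinality matching and one unweighted blossom search. This never accepts wrongly, and after $O(\log n)$ repetitions it is correct with high probability. By \eqref{eq:sizes}, testing all pieces takes time $\Ot(\MM(n))$. The outcome changes only at the numbers $s(e)$ and $z_S$. Binary search over these numbers and $0$ finds a passing $\tau$, as the largest candidate passes trivially. With high probability $\tau\le4\err(\hat a)$. We return $n^2\tau/4$.
\end{proof}

\section{Approximate values via sparse relaxations}\label{sec:relax}

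We first describe the canonical dual at a scale $\theta>0$. The objects defined here are not known to the algorithm.

Put $\eta:=\theta/(2n^2)$, and call a blossom \emph{large} if $z^*_S>\eta$. Consider the pieces of the family of large blossoms. Let $P$ be the set whose piece has the most vertices, with ties broken by a fixed rule. Children of $P$ are taken in this family. We define:
\begin{itemize}
\item $Y(\theta)$, the set of vertices $v\in V$ for which $\{v\}$ is not a child of $P$;
\item $B(\theta)$, the set of edges that have $s^*>\eta$ or do not join two different children of $P$;
\item $y_v:=\pi^*_v-\frac12\sum\{z^*_S: S\supseteq P \text{ is large}\}$ for $v\in V$.
\end{itemize}
The blossoms that are not large have total weight at most $n\eta$. Hence
\begin{equation}\label{eq:flat}
-n\eta\le\varphi^*(uv)-y_u-y_v\le0\qquad\text{if $u,v$ lie in different children of $P$.}
\end{equation}
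Furthermore, for $k,l\notin Y(\theta)$ and any pairs $uk$, $lv$, $uv$,
\begin{equation}\label{eq:hub}
\varphi^*(uv)\le\varphi^*(uk)+\varphi^*(lv)-y_k-y_l+2n\eta .
\end{equation}
To see this, note that the terms in $\pi^*$ cancel, and compare the coefficients of $z^*_S$. For a large $S\supseteq P$ we need $[u\in S]+[v\in S]-1\le[u,v\in S]$, which holds. Any other large blossom contains neither $k$ nor $l$. The remaining blossoms contribute at most $2n\eta$.

\subsection{Normalizing the costs}

For $p\in\R^V$ and $\theta\ge 0$, let
\[
c^p(uv):=c(uv)-p_u-p_v,\qquad K(p,\theta):=\{e\in E:|c^p(e)|>\theta\}.
\]
The \emph{double cover} of $G$ has two copies $v^+,v^-$ of each vertex, and two lifts $u^+v^-$ and $v^+u^-$ of each edge $uv$. Lifts inherit costs and weights.

\begin{lemma}\label{lem:normalize}
Given weights $w\in[1,n^2]^E$, a list of $O(\log n)$ potentials $p\in\R^V$ with the following properties can be computed in time $\Ot(n^2)$.
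\begin{enumerate}[(i)]
\item If the width of $G$ is at most $\delta>0$, then $|c^p(e)|\le2n^2\delta$ for all $e$ and all $p$ on the list.
\item With high probability, for every $\theta>0$ some $p$ on the list has $w(K(p,\theta))\le\alpha\,w(B(\theta))$, where $\alpha=\log^{O(1)}n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Sample a forest $T$ of the double cover by Theorem~\ref{thm:forest}. Choose $q$ such that $q(u^+)+q(v^-)=c(uv)$ on the edges of $T$, with $q=0$ at one vertex of each tree. Put $p_v:=(q(v^+)+q(v^-))/2$. Repeat this independently $O(\log n)$ times.

By \eqref{eq:flat}, every edge outside $B=B(\theta)$ has $|c^y|\le n\eta$. Let $uv\notin B$, and suppose that the paths in $T$ for both of its lifts avoid the lifts of $B$. The residual $c(uv)-q(u^+)-q(v^-)$ is zero if $u^+v^-\in T$. Otherwise it is the alternating sum of $c$ around an even cycle of length at most $2n$. This sum is the same for $c^y$, so its absolute value is at most $2n^2\eta=\theta$. As $c^p(uv)$ is the mean of the two residuals, $uv\notin K(p,\theta)$.

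For $\eta=\delta$ we have $B=\emptyset$, which gives (i). For a fixed $B$, Theorem~\ref{thm:forest} gives $w(K(p,\theta))\le(1+2\alpha_0)w(B)$ with probability at least $1/2$, simultaneously for all $\theta$ with $B(\theta)=B$. There are $O(n^2)$ different sets $B(\theta)$, so (ii) follows by a union bound.
\end{proof}

\paragraph{Exceptional sets} Fix $p$ and $\theta$, and let $x:=y-p$. Place $v^+$ at the point $x_v$ and $v^-$ at the point $-x_v$ of the real line. Cut the line at every gap longer than $2\theta$. This partitions the copies into \emph{classes}, each of diameter at most $4n\theta$.

An edge $uv$ is \emph{strained} if $u^+$ and $v^-$ lie in different classes. By symmetry, this does not depend on the order of $u$ and $v$. A set $X\subseteq V$ is \emph{$(p,\theta)$-exceptional} if it contains $Y(\theta)$ and an end of every strained edge.

\begin{lemma}\label{lem:exceptional}
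Every strained edge belongs to $B(\theta)\cup K(p,\theta)$. If $X$ is $(p,\theta)$-exceptional, then $X$ meets every edge with $c^p<-5n\theta$, and $E\setminus K(p,5n\theta)$ contains a matching that exposes at most $2|X|+1$ vertices.
\end{lemma}
\begin{proof}
We have $c^p(uv)=c^y(uv)+x_u+x_v$. For a strained edge outside $B(\theta)$ this gives $|c^p(uv)|>2\theta-n\eta>\theta$.

If the edge $uv$ avoids $X$, then $|x_u+x_v|\le4n\theta$, and \eqref{eq:flat} gives $|c^p(uv)-s^*(uv)|\le5n\theta$. So $c^p(uv)\ge-5n\theta$, and $uv\notin K(p,5n\theta)$ if it is tight. For the last claim, take an $r$-matching of tight edges and drop the edges that meet $X$.
\end{proof}

\subsection{The relaxation}

Let $A\subseteq E$ and $d\ge\sqrt n$. We call the edges outside $A$ \emph{light}. The procedure \textsc{Relax}$(A,d)$ builds a graph $H$ with $V\subseteq V(H)$ as follows.

Choose each vertex of the double cover independently with probability $\gamma:=1/(8d)$, and let $D$ be the chosen set. Adjacency in the double cover now refers to the lifts of light edges only. For each component $Q$ of the subgraph induced by $D$, let
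\[
L_Q:=\{u: u^+\text{ has a neighbour in }Q\},\qquad R_Q:=\{v: v^-\text{ has a neighbour in }Q\}.
\]
A light edge is \emph{covered} if it can be written as $uv$ with $u\in L_Q$ and $v\in R_Q$ for some $Q$. The graph $H$ consists of $A$, the uncovered light edges, and one gadget for each $Q$ with $L_Q,R_Q\neq\emptyset$. The costs on $A$ will be specified in each use. All other edges of $H$ have cost zero.

For the gadget, take a Bene\v s network \cite{Benes} with at least $|L_Q|$ inputs and $|R_Q|$ outputs. This is a digraph of size $\Ot(|L_Q|+|R_Q|)$ in which any set of inputs can be joined to any equally large set of outputs by node-disjoint paths. Replace each node $i$ by an edge $i_{\rm in}i_{\rm out}$, and each arc $(i,j)$ by the edge $i_{\rm out}j_{\rm in}$. Join each $u\in L_Q$ to $i_{\rm in}$ for an input $i$ of its own. Join each $v\in R_Q$ to $j_{\rm out}$ for an output $j$ of its own.

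If a matching covers all vertices of the gadget, then it matches equally many vertices of $V$ to inputs and to outputs. Conversely, the disjoint paths realize any two disjoint subsets of $L_Q$ and $R_Q$ of equal size. Hence every matching of $G$ \emph{transfers} to a matching of $H$ with the same exposed vertices, in which the covered edges are replaced by gadget edges.

\begin{lemma}\label{lem:sample}
Fix $X\subseteq V$ with $|X|\le d$. With probability at least $1/2$, the set $D$ contains no copy of a vertex of $X$, there are $O(nd)$ uncovered light edges, and $\sum_Q(|L_Q|+|R_Q|)=O(n)$.
\end{lemma}
\begin{proof}
The first property fails with probability at most $2d\gamma=1/4$.

Fix a lift $\xi\zeta$ of a light edge $e$. Let $\mathcal E_e$ be the event that no component induced by $D\setminus\{\xi,\zeta\}$ is adjacent to both $\xi$ and $\zeta$. It is independent of whether $\xi$ and $\zeta$ are chosen. If $\mathcal E_e$ holds and both are chosen, then $\xi\zeta$ is a bridge of the subgraph induced by $D$. There are at most $|D|$ bridges, so $\gamma^2\sum_e\Pr[\mathcal E_e]\le2n\gamma$. If $e$ is uncovered, then $\mathcal E_e$ holds or one of $\xi,\zeta$ is chosen. The expected number of uncovered light edges is thus at most $2n/\gamma+\gamma n^2\le17nd$.

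Let $N_\xi$ be the number of components induced by $D\setminus\{\xi\}$ that are adjacent to $\xi$. It is independent of whether $\xi$ is chosen. For $\xi\in D$, it is at most the degree of $\xi$ in a spanning forest of the subgraph induced by $D$. Hence $\gamma\sum_\xi\mathbb E N_\xi\le2\,\mathbb E|D|=4n\gamma$. A chosen vertex is adjacent to no component other than its own, so $\mathbb E\sum_Q(|L_Q|+|R_Q|)\le6n$.

By Markov's inequality, each of the two counts exceeds eight times its bound with probability at most $1/8$.
\end{proof}

We discard any sample that violates the two size bounds. Thus $H$ is built in time $\Ot(n^2)$, and it has $\Ot(n)$ vertices and $|A|+\Ot(nd)$ edges. Let $a_H$ denote its values.

\begin{lemma}\label{lem:accuracy}
Let $A\supseteq K(p,5n\theta)$, and give the edges of $A$ costs within $\theta$ of $c^p$. Suppose that $D$ contains no copy of a vertex of some $(p,\theta)$-exceptional set $X$. Then $\hat a(r):=a_H(r)-p_r$ has error at most $8n^2\theta$.
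\end{lemma}
\begin{proof}
Fix $r\in V$. Transferring an optimal $r$-matching of $G$ shows that
\[
a_H(r)\le a(r)-p(V-r)+\tfrac52n^2\theta .
\]

Now take an optimal $r$-matching of $H$. In each gadget, pair the vertices matched to inputs arbitrarily with those matched to outputs, and give these pairs cost zero. Together with the edges of $G$ that are used, this gives a partition $M$ of $V-r$ into pairs, of total cost $a_H(r)$. We claim that for each $uv\in M$, the number $\varphi^*(uv)-p_u-p_v$ exceeds the cost of the pair by at most $15n\theta$. For an edge of $G$ kept in $H$, this follows from $\varphi^*\le c$.

For a pair from the gadget of $Q$, there are light edges $uk$ and $lv$ with $k^-,l^+\in Q$. Since $Q$ avoids the copies of $X$, none of its edges is strained, and $k,l\notin Y(\theta)$. So $Q$ lies in one class and $|x_k+x_l|\le4n\theta$. By \eqref{eq:hub},
\[
\varphi^*(uv)-p_u-p_v\le c^p(uk)+c^p(lv)-x_k-x_l+2n\eta\le15n\theta .
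\]
This proves the claim. Equation \eqref{eq:weak} holds for arbitrary pairs, and therefore
\[
a(r)=\ell^*(r)\le\varphi^*(M)\le a_H(r)+p(V-r)+\tfrac{15}2n^2\theta .\qedhere
\]
\end{proof}

\section{The strongly polynomial algorithm}\label{sec:alg}

Graphs with fewer than $256$ vertices are solved directly. For larger graphs we use Algorithm~\ref{alg:main}. One execution of its loop, without the recursive calls, is a \emph{phase}. Throughout a phase, $n$ is the number of vertices at its start, and
\[
\sigma:=\Big\lceil\sqrt{\MM(n)/n}\Big\rceil\ge\sqrt n,\qquad \lambda:=\frac1{30\alpha}.
\]
The algorithm maintains the current graph $G$, edge weights $w$, and an upper bound $\delta$ on the width. The initial $\delta$ is valid by Lemma~\ref{lem:stable} applied to $\hat a=0$. An edge keeps its identity and its weight when its ends are contracted into new vertices.

Two kinds of steps alternate. A \emph{refinement} solves a rounded relaxation and divides $\delta$ by at least $n$. A \emph{jump} solves a relaxation with exact real costs, and may pass any number of orders of magnitude at once. A jump includes as many edges in $A$ as it can afford. We say that $A\subseteq E$ is \emph{affordable} for $p$ if
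\begin{enumerate}[(a)]
\item $|A|\le n\sigma$;
\item the edges of $A$ with $c^p<0$ contain no matching of size greater than $\sigma$;
\item $E\setminus A$ contains a matching that exposes at most $2\sigma+1$ vertices.
\end{enumerate}
The empty set is affordable, and so is every subset of an affordable set.

\begin{algorithm}[htb]
\caption{\textsc{Rescaling-Matching}}\label{alg:main}
\begin{algorithmic}[1]
\Require A factor-critical graph $G$ with real costs $c$.
\Ensure The values of $G$.
\State $w:=\mathbf 1$; \ $\delta:=1+4n\max_e|c(e)|$.
\For{$t=1,2,\ldots$}
  \State Compute the list of potentials of Lemma~\ref{lem:normalize}.
  \If{$t$ is odd}\Comment{jump}
    \For{each $p$ on the list}
      \State Let $A$ be the largest affordable set of the form $K(p,\tau)$ with $\tau\ge0$.
      \State Draw $O(\log n)$ graphs $H$ by \textsc{Relax}$(A,\sigma)$, with costs $c^p$ on $A$.
      \State For each, compute $\hat a:=a_H-p$ by Theorem~\ref{thm:edmonds}, and $\eps:=\textsc{Certify}(\hat a)$.
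    \EndFor
    \State Keep the pair $(\hat a,\eps)$ with the least $\eps$.
    \State $\theta:=\eps/(16n^4)$; choose $p$ on the list minimizing $w(K(p,\theta))$.
  \Else\Comment{refinement}
    \State $\theta:=\delta/(64n^5)$; choose $p$ on the list minimizing $w(K(p,\theta))$.
    \State $A:=K(p,5n\theta)$; round $c^p$ on $A$ to multiples of $\theta$.
    \For{$d=\sigma,2\sigma,4\sigma,\ldots$, until a pair $(\hat a,\eps)$ with $\eps\le8n^4\theta$ is found}
      \State Draw $O(\log n)$ graphs $H$ by \textsc{Relax}$(A,d)$, with the rounded costs on $A$.
      \State For each, compute $\hat a:=a_H-p$ by Theorem~\ref{thm:GT}, and $\eps:=\textsc{Certify}(\hat a)$.
    \EndFor
  \EndIf
  \State Multiply $w(e)$ by $1+\lambda$ for all $e\in K(p,\theta)$.\Comment{rescaling}
  \State Call \textsc{Reduce}$(\hat a,\eps)$; \ $\delta:=\min\{\delta,8\eps\}$.
  \State \textbf{if} $\eps=0$ \textbf{then} read off the values of $G$ from the dual of $\hat a$, and leave the loop.
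  \State \textbf{if} no piece has more than $(n+1)/2$ vertices \textbf{then} set all pieces aside, and leave the loop.
  \State Solve recursively the pieces below the largest piece, from the bottom up.
  \State Let $G$ be the largest piece, with the costs of Lemma~\ref{lem:pieces}; set the other unsolved pieces aside.
\EndFor
\State Solve recursively the pieces set aside, from the bottom up; combine the values by Lemma~\ref{lem:pieces}.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:phase}
With high probability, a phase takes time $\Ot\big(n^{3/2}\sqrt{\MM(n)}\big)$.
\end{theorem}

If a phase exceeds this time bound, produces a weight above $n^2$, or discards all samples of a jump, we abandon it and call the algorithm afresh on the current graph. The proof below shows that this is unlikely.

\subsection{Analysis}

Let $G_t$ be the graph at the start of step $t$. Let $p_t,\theta_t$ be the parameters used for rescaling in that step, and let $\eta_t=\theta_t/(2n^2)$. We write $K_t=K(p_t,\theta_t)$, $B_t=B(\theta_t)$ and $Y_t=Y(\theta_t)$, all taken in $G_t$. A final jump with $\eps=0$ is left out of this notation.

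We assume that all high-probability guarantees hold. The arguments apply to every initial segment of the phase and bound its length by $\Ot(n)$, so a union bound justifies the assumption.

\begin{lemma}\label{lem:survive}
Each edge belongs to at most $15$ of the sets $B_t$, and $\sum_t|Y_t|\le30n$.
\end{lemma}
\begin{proof}
After step $t$ we have $\delta\le128n^4\theta_t\le n^7\eta_t$. A refinement gives $8\eps\le\delta/n$. So the graph $G':=G_{t+15}$, if the phase reaches it, has width at most $\eta_t$.

By Lemma~\ref{lem:pieces}, the vertices of $G'$ are disjoint blossoms or singletons of $G_t$, and their union is a blossom $P'$. A large blossom of $G_t$ that meets two vertices of $G'$ must contain $P'$. Otherwise it would be a proper blossom of $G'$ of weight above $\eta_t$.

Let $P''$ be the smallest large blossom containing $P'$, or the whole vertex set of $G_t$ if there is none. Vertices of $G_t$ lying in different vertices of $G'$ then lie in different children of $P''$. So $P''$ has more than $(n+1)/2$ children, and \eqref{eq:sizes} shows that it is the set $P$ of Section~\ref{sec:relax}.

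Consequently, every edge of $G'$ joins different children of $P$. Its canonical slack is at most $\eta_t$, so it is not in $B_t$. Likewise, a vertex of $G_t$ that is still a vertex of $G'$ lies in no large proper subset of $P$, so it is not in $Y_t$. At most $2n$ different vertices occur in a phase, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:weights}
All weights stay below $n^2$. There is $\Lambda=\log^{O(1)}n$ such that each edge belongs to $B_t\cup K_t$ in at most $\Lambda$ steps. In particular, $\sum_t|K_t|=\Ot(n^2)$.
\end{lemma}
\begin{proof}
Let $w_t$ be the weights at the start of step $t$, and let an edge keep its last weight after it leaves the graph. Let $W$ be the total weight of the $m$ initial edges after some number of steps. Weights never decrease, so Lemmas~\ref{lem:normalize}(ii) and \ref{lem:survive} give
\[
W=m+\lambda\sum_tw_t(K_t)\le m+\lambda\alpha\sum_tw_t(B_t)\le m+15\lambda\alpha W=m+W/2 .
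\]
Thus $W\le2m<n^2$, and each edge is rescaled $O(\alpha\log n)$ times.
\end{proof}

The next lemma turns this bound for edges into a bound for vertices.

\begin{lemma}\label{lem:cover}
For each step $t$ and all $p,\theta$, there is a $(p,\theta)$-exceptional set $X_t(p,\theta)$ of $G_t$, determined by $p$, $\theta$ and the earlier steps, such that the following hold.
\begin{enumerate}[(i)]
\item For fixed $t$ and $p$, the set $X_t(p,\theta)$ takes $O(n^2)$ values as $\theta$ varies.
\item The sets $X_t:=X_t(p_t,\theta_t)$ satisfy $\sum_t|X_t|=\Ot(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega$ be the set of the $2n$ copies of the vertices of $G_1$. The classes of $(p,\theta)$ in $G_t$ induce a partition of $\Omega$. Namely, $v^\pm$ is put in the class of $u^\pm$, where $u$ is the vertex of $G_t$ containing $v$. Copies of vertices that lie in no vertex of $G_t$ form one further class.

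For $\xi,\zeta\in\Omega$, let $\rho_t(\xi,\zeta)$ be the number of steps $i<t$ in which the partition of $(p_i,\theta_i)$ separated $\xi$ from $\zeta$. This is a pseudometric. Let $\xi\zeta$ be a lift of an edge of $G_t$, taken at its original ends in $G_1$. Then $\rho_t(\xi,\zeta)$ counts the earlier steps in which the edge was strained. By Lemmas~\ref{lem:exceptional} and \ref{lem:weights},
\begin{equation}\label{eq:short}
\rho_t(\xi,\zeta)\le\Lambda .
\end{equation}

For every $\xi\in\Omega$, define a number $\Phi_t(\xi)\in[1,2n]$ and a probability distribution $\mu_\xi$ on $\Omega$ by
\[
\Phi_t(\xi):=\sum_{\chi\in\Omega}e^{-\rho_t(\xi,\chi)/\Lambda},\qquad \mu_\xi(\chi):=\frac{e^{-\rho_t(\xi,\chi)/\Lambda}}{\Phi_t(\xi)} .
\]
Call $\xi$ \emph{displaced} by $(p,\theta)$ if $\mu_\xi$ has mass at least $1/10$ outside the class of $\xi$. Let $X_t(p,\theta)$ consist of $Y(\theta)$ and of the vertices of $G_t$ that contain an original vertex with a displaced copy.

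Let $\xi\zeta$ be a lift of a strained edge, and suppose that $\zeta$ is not displaced. By \eqref{eq:short} and the triangle inequality, $\mu_\xi\ge e^{-2}\mu_\zeta$ pointwise. So $\mu_\xi$ gives mass at least $0.9e^{-2}>1/10$ to the class of $\zeta$, and $\xi$ is displaced. Hence $X_t(p,\theta)$ is exceptional.

As $\theta$ varies, the family of large blossoms takes at most $n$ values. Each of them fixes $Y(\theta)$ and $x$, and leaves at most $2n$ possible partitions. This proves (i).

The number $\Phi_t(\xi)$ never increases with $t$. If $\xi$ is displaced by $(p_t,\theta_t)$, then
\[
\Phi_{t+1}(\xi)\le\Big(1-\frac{1-e^{-1/\Lambda}}{10}\Big)\Phi_t(\xi)\le\Big(1-\frac1{20\Lambda}\Big)\Phi_t(\xi).
\]
So each $\xi$ is displaced in at most $20\Lambda\ln(2n)$ steps. Together with Lemma~\ref{lem:survive}, this proves (ii).
\end{proof}

\begin{lemma}\label{lem:steps}
With high probability, a phase has $\Ot(n/\sigma)$ steps, and each refinement $t$ ends with $d\le\max\{\sigma,2|X_t|\}$.
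\end{lemma}
\begin{proof}
Consider a refinement. The set $X_t$ is determined before any call to \textsc{Relax}. Once $d\ge|X_t|$, Lemma~\ref{lem:sample} shows that with high probability some retained sample avoids $X_t$. Lemmas~\ref{lem:accuracy} and \ref{lem:certify} then give $\eps\le8n^4\theta_t$.

Now consider a jump. Here $p_t$ and $\theta_t$ depend on the samples, so we use Lemma~\ref{lem:cover}(i) and a union bound. With high probability, for every $p$ on the list and every $\theta$ with $|X_t(p,\theta)|\le\sigma$, some retained sample drawn for $p$ avoids $X_t(p,\theta)$.

Suppose that $\eps>0$, $|X_t|\le\sigma$ and $|K_t|\le n\sigma$. The set $K(p_t,5n\theta_t)\subseteq K_t$ is affordable by Lemma~\ref{lem:exceptional}. It is therefore contained in the set $A$ used for $p_t$. Lemmas~\ref{lem:accuracy} and \ref{lem:certify} give $\eps\le8n^4\theta_t=\eps/2$, a contradiction.

So every jump except possibly the last has $|X_t|>\sigma$ or $|K_t|>n\sigma$. By Lemmas~\ref{lem:weights} and \ref{lem:cover}(ii), there are $\Ot(n/\sigma)$ such steps.
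\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
In each step, computing the potentials and the calls to \textsc{Relax}, \textsc{Certify} and \textsc{Reduce} take time $\Ot(\MM(n))$. The binary searches for the largest affordable sets take the same time.

In a jump, $H$ has $\Ot(n)$ vertices and $\Ot(n\sigma)$ edges. We build a structured pair in $H$ as follows. Let $C$ be the vertex set of a maximal matching of negative edges; then $|C|\le2\sigma$ by (b). Put $z=0$, and let $\pi=-\max_e|c^p(e)|$ on $C$ and $\pi=0$ elsewhere. This is a dual in which all zero-cost edges of $H-C$ are tight. By (c) and transfer, these edges contain a matching that exposes at most $6\sigma+1$ vertices of $H$. We find one in time $\Ot(n^{3/2}\sigma)$ by \cite{MV}. With Theorem~\ref{thm:edmonds}, the values of $H$ are thus computed in time $\Ot(n\sigma^2)$.

In a refinement, the rounded costs divided by $\theta$ are integers of absolute value $O(n^7)$, by Lemma~\ref{lem:normalize}(i). Each is found by binary search. Since $A\subseteq K_t$, Lemma~\ref{lem:steps} shows that the calls to Theorem~\ref{thm:GT} take time $\Ot\big(\sqrt n\,(|K_t|+n\sigma+n|X_t|)\big)$.

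Summing over the $\Ot(n/\sigma)$ steps and using $\sigma\ge\sqrt n$, we obtain
\[
\Ot\Big(\frac n\sigma\big(\MM(n)+n\sigma^2\big)+\sqrt n\sum_t|K_t|+n^{3/2}\sum_t|X_t|\Big)
=\Ot\Big(\frac{n\,\MM(n)}\sigma+n^2\sigma+n^{5/2}\Big).
\]
The choice of $\sigma$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Correctness.} The bound returned by \textsc{Certify} is always valid, so Lemma~\ref{lem:pieces} applies to every call of \textsc{Reduce}. If $\eps=0$, then the dual of $\hat a$ is canonical, the values are $\ell^*$, and all pieces have width zero. The computed values are therefore always correct.

The algorithm ultimately decomposes the input into pieces that have constant size or width zero. To find an optimal $r$-matching, we go through these pieces from the top down, as in Lemma~\ref{lem:pieces}(ii). In a piece of width zero, any matching that exposes only the required vertex will do. This takes expected time $\Ot(\MM(n))$.

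\smallskip\noindent
\emph{Running time.} Abandoned phases change the expected time by a constant factor, since the reductions they made remain valid. The other recursive calls are on graphs whose sizes satisfy $n_i-1\le(n-1)/2$ and $\sum_i(n_i-1)\le n-1$. So the recursion has depth $O(\log n)$, and the graphs at each depth have $O(n)$ vertices in total. The bound follows from Theorem~\ref{thm:phase}.

\smallskip\noindent
\emph{Encoding length.} Suppose that the input is rational. By Lemma~\ref{lem:pieces}, every edge cost and every value in a piece is the cost of a matching of the graph with which the recursion started. Apart from these and the weights, the only number carried from one step to the next is $\delta$. It never increases. Its new value is a combination of the current costs and its old value, with coefficients that have a common denominator $n^{O(1)}$. As a phase has $\Ot(n)$ steps, all numbers have polynomial encoding length.
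\end{proof}

\section{Related problems and limitations}\label{sec:remarks}

Theorem~\ref{thm:main} applies to every problem that reduces to \eqref{prob} on $O(n)$ vertices in time $O(n^2)$. By the standard reductions \cite[Chapters 26, 27 and 29]{Schrijver}, these include maximum-weight matching, minimum-cost matching of a prescribed size, and minimum-cost edge cover. They also include shortest $s$--$t$ paths in undirected graphs with negative edges and no negative cycle. Christofides' algorithm for the metric travelling salesman problem runs within the same bound on a real distance matrix.

The theorem gives no improvement on Gabow's bound when $m=O(n^{3/2})$, because our relaxations may keep $n\sigma\ge n^{3/2}$ edges. We do not know whether time $\Ot(m\sqrt n)$ is achievable for real costs at all densities. We also do not know a deterministic subcubic algorithm.

\appendix
\section{Proofs of the statements in Section~\ref{sec:prelim}}\label{app}

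\begin{proof}[Proof of Theorem~\ref{thm:edmonds}]
A search of Edmonds' algorithm for perfect matchings starts from any structured pair and maintains one. If the matching is not of maximum cardinality, the search enlarges it. A search takes time $O((m+n)\log n)$ \cite{GMG}.

After $(k-1)/2$ searches, one vertex is exposed. Run one more search from it, until no further event can occur. The outer vertices are then exactly the vertices $r$ that have an $r$-matching. For each of them, switching along the tight alternating path to $r$ gives a structured pair that exposes only $r$. So $a(r)=\ell(r)$ by \eqref{eq:weak}. If $G$ is factor-critical, then all vertices are outer, and the search tree is the single blossom $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GT}]
Given a graph with a perfect matching and polynomially bounded integer costs, the algorithm of \cite{GT} runs in time $\Ot(m\sqrt n)$. It returns a perfect matching, blossoms and dual variables that satisfy feasibility and tightness up to $O(1)$ on each edge. They form a structured pair once each cost is changed by $O(1)$.

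Multiply the costs by $Cn$ for a large constant $C$. Attach a pendant vertex to the given vertex, run this algorithm, and delete the pendant vertex, which lies in no blossom. Theorem~\ref{thm:edmonds} with $k=1$ gives all values for the changed costs. They are within $O(n)$ of $Cn\cdot a(r)$, so rounding recovers $a(r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
The sampling algorithm of Bencz\'ur and Karger \cite{BK} computes weights $w'$ with $\mathbb E\,w'(e)=w(e)$ in time $\Ot(n^2)$. With probability at least $3/4$, the support of $w'$ has $\Ot(n)$ edges and all cuts are preserved within a factor $2$.

For an edge $f$ of a spanning forest $T$, let $\mathrm{load}_T(f)$ be the $w'$-weight of the cut defined by deleting $f$ from its tree. Let it be zero for $f\notin T$. There is a distribution on spanning forests of the support with $\mathbb E\,\mathrm{load}_T(f)\le\alpha_1w'(f)$ for every $f$, where $\alpha_1=\log^{O(1)}n$ \cite{Racke,AF}. For a graph with $m'$ edges it can be computed in time $\Ot(m'^2)$ \cite[Section 5]{Madry}, which is $\Ot(n^2)$ here. We sample $T$ from it.

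By Markov's inequality, $\sum_{f\in B}\mathrm{load}_T(f)\le4\alpha_1w(B)$ with probability at least $3/4$. An edge whose path in $T$ contains $f$ crosses the cut of $f$. When both events hold, the edges whose paths meet $B$ therefore have $w$-weight at most $8\alpha_1w(B)$.
\end{proof}

\end{document}
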